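\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}

\title{Constant cycle surfaces and $0$-cycles of hyper-K\"ahler fourfolds of $K3^{[2]}$ type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

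Let $X$ be a projective hyper-K\"ahler manifold of dimension $2n$, and let $S_iX$ be the set of points whose rational equivalence class contains a subvariety of dimension $i$. Voisin proves in \cite[Theorem 0.7]{Vo} that a subvariety of codimension $i$ contained in $S_iX$ is algebraically coisotropic, with constant cycle leaves. Her proposed splitting of the Bloch-Beilinson filtration on $\CH_0(X)$ rests on the existence of such subvarieties.

\begin{conj}\label{conj} (Voisin \cite[Conjecture 0.4]{Vo}) One has $\dim S_iX=2n-i$ for $0\leq i\leq n$.
\end{conj}

For manifolds of $K3^{[n]}$ type, the case $i=1$ is settled in \cite{CMP}, \cite{MP2}. The next case, $n=i=2$, asks for a {\it constant cycle surface}, that is, a surface whose points are all rationally equivalent in $X$. It is attributed in \cite{Vo} to an early version of \cite{CMP}, but is not part of the published paper; see \cite{MP1} for a list of known cases. Such surfaces are known in two locally complete families, double EPW sextics \cite{Fe} and Fano varieties of lines \cite{Vo}, \cite{Hu}. They are also known on special members of the other families, such as Lagrangian fibrations \cite{Lin} and moduli spaces of sheaves \cite{SYZ}. Our main result is the following, where $q$ is the Beauville-Bogomolov form.

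\begin{theo}\label{main} Let $X$ be a fourfold of $K3^{[2]}$ type with an ample class $h$, $q(h)=2d$. Assume that $d$ is a sum of three squares, that is, $d\neq 4^a(8b+7)$. Then $X$ contains a constant cycle surface, and Conjecture \ref{conj} holds for $X$.
\end{theo}

This covers five sixths of all degrees, in both divisibilities. Every projective $X$ of Picard number $\geq2$ has such a class $h$ (Remark \ref{last}). We fall short of the full conjecture for this deformation type: the fourfolds of Picard number one with $d=4^a(8b+7)$ are not treated.

The proof is a calculation with relations between points which hold along Lagrangian subvarieties of products. The following result, valid in every dimension, allows one to cancel terms in such relations.

\begin{theo} (Cf. Theorem \ref{contr}) Let $M$ be a generic polarized manifold of $K3^{[m]}$ type and $Y$ a projective symplectic manifold of dimension $2r$. Let $\Gamma\subset Y\times M\times M$ be Lagrangian for $\sigma_Y+\sigma_M-\sigma_M$. Then the points $(y,x_1,x_2)\in\Gamma$ with $[x_1]=[x_2]$ in $\CH_0(M)$ project to a subset of dimension $\geq r$ of $Y$.
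\end{theo}

We construct Lagrangian subvarieties on which, up to constants,$$3[x]=[y_1]+[y_2]+[y_3],\quad{\rm respectively}\quad [y_1]+[y_2]+[y_3]=0.$$
Cancelling the $y_i$ gives the surface. The first subvariety exists in every degree and comes from rank $3$ bundles on curves of genus $2$. The second comes from self-dual bundles on $X$ and from triality, and this is where the condition on $d$ appears.

Several ideas are borrowed. Adding rational tails to a curve so that its class stays algebraic goes back to Bogomolov and Mumford; see \cite{MP2} for the hyper-K\"ahler version. Deforming sheaves on a $K3$ surface as complexes on $X$ is in the spirit of \cite{MM}, \cite{OG}. The involution of Section \ref{sec3} is of the Prym type introduced in \cite{MT}, and its quotient may be related to the $20$-dimensional example whose announcement is reported in \cite[\S2.4]{BMS}. The rank $8$ bundle of Section \ref{sec4} is a relative of Markman's bundle \cite{Ma4}.

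The paper is organized as follows. Section \ref{sec1} proves the cancellation theorem, and Section \ref{sec2} sets up the moduli spaces. Sections \ref{sec3} and \ref{sec4} construct the relations, and Section \ref{sec5} combines them.

\subsection{Conventions and links}

We work over $\CC$, and Chow groups have $\QQ$-coefficients. A polarized manifold is {\it generic} if its moduli point lies on no proper subvariety, defined over $\overline{\QQ}$, of its component of the moduli space. Polarized fourfolds of $K3^{[2]}$ type have divisibility $1$ or $2$, the latter only for $d\equiv3$ mod $4$. For given degree and divisibility their moduli space is irreducible \cite{De}, so its generic members are conjugate under ${\rm Aut}\,\CC$. Constant cycle surfaces specialize, so it suffices to treat one generic member.

For $\xi\in\CH^k(Y\times X)$ we write $\xi(y)=\xi_*[y]$. The symbol $\equiv$ between such expressions means equality up to a constant cycle.

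\begin{Defi} Let $X$ be a hyper-K\"ahler fourfold and $k\in\{2,4\}$. Let $Y_i$ be projective hyper-K\"ahler manifolds with cycles $\xi_i\in\CH^k(Y_i\times X)$ inducing nonzero maps $H^{6-k,4-k}(X)\to H^{2,0}(Y_i)$. A {\rm link} for the relation $\sum\xi_i(y_i)\equiv0$ is a subvariety of $\prod Y_i$, of half the dimension, on which this relation holds.
\end{Defi}

By Mumford's theorem, any subvariety on which the relation holds is isotropic for a symplectic form, so it has at most half the dimension. The level sets of $\sum \xi_i$ are countable unions of subvarieties, so an analytic germ of a link is enough to produce a link.

\section{Chains of rational curves and cancellation\label{sec1}}

We need Ran's estimate \cite{Ra} without compactness.

\begin{lemm}\label{ran} Let $\mathcal{W}\to T$ be a smooth family of holomorphic symplectic manifolds $(W_t,\sigma_t)$ of dimension $2m$ over a smooth germ. Let $C\to W_0$ be an unramified map from a tree of rational curves, whose class has period zero for every $\sigma_t$. Then all components of the space of deformations of $C$ in the fibers have dimension $\geq2m-2+\dim T$.
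\end{lemm}
\begin{proof} Pass to an \'etale neighborhood in which $C$ is embedded. Near a smooth point of $C$, choose relative Darboux coordinates $z,y,\ldots$, with $z$ a coordinate on $C$. Cut along $|z|={\rm const}$ and glue back by $y\mapsto y+\epsilon/z$. This gives a family of symplectic manifolds with one more parameter $\epsilon$, in which the period of $C$ is $\pm2\pi i\epsilon$. As $\chi(N_C)=2m-3$, the deformations of $C$ in the larger family have dimension $\geq 2m-2+\dim T$. Holomorphic curves have period zero, so they all lie over $\epsilon=0$.
\end{proof}

Call a leaf $R$ of the tree $C$ a {\it tail} if it is a fiber of an immersed $\PP^1$-bundle $E$ of dimension $2m-1$, and the adjacent component is transverse to $E$.

\begin{lemm}\label{tail} Removing a tail gives a bijection between the deformations in $W_0$ of $C$ and those of the remaining tree.
\end{lemm}
\begin{proof} In the \'etale neighborhood, $E\cdot C=-2+1<0$. Hence every nearby curve contains a fiber of $E$, necessarily the one met by the rest of the curve.
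\end{proof}

Our tails come from moduli spaces $\pi:M\to|L|$ of one-dimensional sheaves on a possibly twisted $K3$ surface. Take a line bundle on an integral nodal curve in $|L|$ and vary the gluing at one node. This describes a rational curve, which we call a {\it ruling}. The rulings are the fibers of an immersed $\PP^1$-bundle, whose image has normal crossings at the two ends of each ruling. Thus a curve transverse to this divisor can be given a chain of any number of rulings as successive tails. A ruling can be prolonged in the same way.

\begin{theo}\label{contr} Let $(M,\gamma)$ be a generic polarized manifold of $K3^{[m]}$ type, $m\geq2$, and $(Y,\sigma_Y)$ a projective symplectic manifold of dimension $2r$. Let $\Gamma\subset Y\times M\times M$ be Lagrangian for $\sigma_Y+\sigma_M-\sigma_M$. Then $Y$ contains an $r$-dimensional subvariety each point $y$ of which lifts to some $(y,x_1,x_2)\in\Gamma$ with $[x_1]=[x_2]$.
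\end{theo}
\begin{proof} Let $\widetilde\Gamma$ be a resolution of $\Gamma$, and let $\Gamma'\subset\widetilde\Gamma$ be the preimage of a very general complete intersection of codimension $r$ in $Y$. The set of $y$ as in the statement is a countable union of subvarieties. So it suffices to find one point of $\Gamma'$ with $[x_1]=[x_2]$. Spread all the data out to smooth families over a variety $T$, smooth over the moduli space of $(M,\gamma)$, whose very general fibers are conjugate to the given data. We shall find such a point for all $t$ in a nonempty classical open subset of $T$.

\medskip
{\it Step 1: a special fiber.} Let $f_1$ be a primitive isotropic class of divisibility one with $q(\gamma,f_1)\gg0$. The index of $\langle\gamma,f_1\rangle$ in its saturation divides $q(\gamma)$. Moreover
$$q(a\gamma+bf_1)=a^2q(\gamma)+2ab\,q(\gamma,f_1),$$
so this saturation has no vector of small negative square. The Hodge loci of these classes are infinitely many divisors, so one of them meets $T$. Let $t_1$ be a very general point of it.

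By \cite{BM}, the positive cone of $M_{t_1}$ has no walls. Its two isotropic rays $f_1,f_2$ define fibrations $\pi_i:M_{t_1}\to|L_i|=\PP^m$ as above, for twisted $K3$ surfaces $S_i$. A very general fiber of $\pi_i$ is a simple abelian variety, as the monodromy is Zariski dense. By \cite{Ch}, $|L_i|$ contains an integral nodal rational curve. Let $F_i\supset(\CC^*)^m$ be the fiber over it.

We claim that $\pi_1\times\pi_2:\Gamma'\to\PP^m\times\PP^m$ is dominant. A curve in $\Gamma$ contracted in $Y$ has two classes $\beta_1,\beta_2\in H_2(M,\QQ)$. Transport a lift of it to the nearby fibers of $\widetilde\Gamma$. By isotropy, $\beta_1-\beta_2$ has period zero throughout $T$, so it is proportional to $\gamma$. This is impossible if the curve is also contracted by $\pi_1\times\pi_2$, since then $\beta_i\in\QQ_{\geq0}f_i$. Thus the fibers of $\Gamma\to\PP^m\times\PP^m$ are finite over $Y$. Their images are isotropic, so they have dimension $\leq r$. As $\dim\Gamma=r+2m$, the claim follows.

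Now move to a nearby point $t_0$ of Picard number $3$ in the same Hodge locus, and write $M=M_{t_0}$. The fibrations, the fibers $F_i$ and the dominance persist. Components of curves in $|L_i|$ remain proportional to $L_i$. Hence tensoring by a nontrivial line bundle orthogonal to $L_i$ is a parabolic automorphism $g_i$ of $M$.

In local flat coordinates on the smooth fibers of $\pi_i$, $g_i$ is the translation by a function $b_i$ from the base to $\mathbb{R}^{2m}/\mathbb{Z}^{2m}$. By \cite{AC}, this Betti map is generically a local diffeomorphism. We have $g_1^jf_2=f_2+jc+j^2af_1$, with $a>0$ and $c$ independent of $f_1,f_2$. So for a large $J$, the class $\gamma$ is interior to the cone spanned by the three classes $g_1^jf_2$, $j=0,\pm J$. Let $E$ be the locus of smooth points of the fibers of $\pi_2$ over integral one-nodal curves.

\medskip
{\it Step 2: tails.} Let $A$ be a simple abelian variety, $\Theta^\circ$ a dense Zariski open subset of a divisor $\Theta$, and $\nu\neq0$ a tangent vector. Then every translate of $\CC\nu$ meets $\Theta^\circ$ transversally somewhere. Indeed, the translate is Zariski dense and meets the ample divisor $\Theta$. Near an intersection point, the leaves of $\nu$ meeting $\Theta$ badly form a proper analytic subset of the leaf space. The closure of our leaf is a translated real subtorus whose tangent space spans that of $A$ over $\CC$. So some leaf in this closure has a good intersection point, hence so has our leaf.

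Let $R\subset F_2$ be a very general ruling. Choose a point of $R$ lying on a simple fiber $A$ of $\pi_1$, at which $b_1\circ\pi_{1|R}$ is immersive. Take discs of radius $\rho/n$ near this point in nearby rulings. Their images under $g_1^n$ are $C^1$-close to translates of a disc of radius $\rho$ in a one-parameter subgroup of $A$. By the previous paragraph and compactness of $A$, one $\rho$ suffices for all translates. So for $n\gg0$ and every ruling $R'$ near $R$, the curve $g_1^nR'$ meets each of the three divisors $g_1^jE$ transversally somewhere.

Attach a chain of rulings at each of these three points, and prolong $g_1^nR'$ itself. By the choice of $J$, the four lengths can be chosen so that the total class is proportional to $\gamma$. Lemma \ref{ran} then applies over $T$.

Two very general points of $F_2$ are joined by $m$ very general rulings, one for each node. We therefore get open sets $O_1,O_1'\subset F_2$ such that, for $n\gg0$, any point of $g_1^nO_1$ is joined to any point of $g_1^nO_1'$ by $m$ curves having such tails. Symmetrically we get $O_2,O_2'\subset F_1$, for $g_2$.

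\medskip
{\it Step 3: closing the chain.} Over a suitable ball in $\PP^m\times\PP^m$, branches of $O_1\times O_2$ and of $\Gamma'$ are graphs of functions $\phi,\psi$ in flat coordinates. For $n\gg0$, the equation $n(b_1,b_2)+\phi-\psi\in\mathbb{Z}^{4m}$ has an isolated solution, by the inverse function theorem. This gives an isolated point $(x_1,x_2)$ of $\Gamma'$ over $g_1^nO_1\times g_2^nO_2$. The diagonal of $M$ also dominates $\PP^m\times\PP^m$, so in the same way we get an isolated point $x\in g_1^nO_1'\cap g_2^nO_2'$. Join $x_1$ to $x$, and $x$ to $x_2$, by $2m$ two-pointed trees as in Step 2.

Consider the deformations over $T$ of these trees together with the point of $\Gamma'$. These are $2m+1$ spaces of relative dimension $\geq2m$, subject to $2m+1$ incidence conditions of codimension $2m$. So the solution space has dimension $\geq\dim T$.

Over $t_0$, Lemma \ref{tail} shows that the first $m$ curves remain translates by $g_1^n$ of rulings in a single fiber of $\pi_2$. All $m$ nodes persist, so this fiber is $F_2$. The same holds for the last $m$ curves and $F_1$. Hence our solution is isolated over $t_0$, and the solution space covers a neighborhood of $t_0$.
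\end{proof}

Products of links are links, so we obtain the following rule.

\begin{coro}\label{cancel} Relations admitting links can be added and multiplied by nonzero rational numbers. A pair of terms $\xi(x_1)-\xi(x_2)$, with $x_i$ in a generic polarized manifold of $K3^{[m]}$ type, can be erased. The new link lies in the projection of the old one.
\end{coro}

\section{Complexes on $X$ and their Chern classes\label{sec2}}

Let $S$ be a projective $K3$ surface and $X_0=M(v)$, $v^2=2$, with universal family $\mathcal{E}$. We consider two cases, each with a duality $\DD$ of $D^b(S)$ fixing every $\mathcal{E}_x$.

\medskip
(A) $v=(1,0,-1)$ and $X_0=S^{[2]}$. Here $\DD E=T_{\cO}(E^\vee)$, where $T_\cO$ is the spherical twist.

(B) $S$ is a double plane with involution $\iota$, and $v=(0,H,\chi)$. Here $\DD E=\iota^*E^\vee(\chi H)[1]$.

\medskip
Define a functor $F$ by $F(E)_x=R\Hom(\mathcal{E}_x,E)[1]$. We normalize it so that the rank $2$ complexes $F(\mathcal{E}_y)$ have trivial determinant. Its values are then twisted by a class in $H^2(X_0,\mu_2)$, which extends to all deformations of $X_0$; twists will be left implicit. Serre duality gives $F(\DD E)=F(E)^\vee$. We use two known facts.

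\begin{enumerate}
\item[(F1)] The composite of $F$ with its right adjoint is ${\rm id}\oplus{\rm id}[-2]$. Hence
$$\Ext^i(FE,FE')=\Ext^i(E,E')\oplus\Ext^{i-2}(E,E').$$
This is \cite{Ad}, \cite{MM} in case (A). In case (B) it is proved in \cite{ADM} for Picard number one. It then holds on a Zariski open set of double planes, in which we take $S$.
\item[(F2)] By the monodromy invariance of \cite{Ma3}, if $E$ has Mukai vector $w$, then $\ch(FE)=(v,w)a+cb$ in cohomology. Here $c\in H^2(X_0,\QQ)=v^\perp_\QQ$ is the projection of $w$, and $a,b$ are polynomials in $c_2(X_0)$.
\end{enumerate}

Let $h\in v^\perp$ be ample, and let $N$ be the saturation of $\langle v,h\rangle$; it is positive definite. Let $\mathcal{X}\to\Delta$ be a deformation of $(X_0,h)$, over a small disc in an algebraic curve, whose very general fiber $X=X_t$ is generic.

\begin{prop}\label{smooth} Let $E\in D^b(S)$ be simple, without negative self-extensions, and of Mukai vector $w\in N\setminus0$. The relative moduli space of complexes on $\mathcal{X}/\Delta$ is smooth over $\Delta$ at $FE$, and its central fiber there is the moduli space of $E$.
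\end{prop}
\begin{proof} The last assertion follows from (F1), which also gives $\dim\Ext^2(FE,FE)=2$. By (F2), $\ch(FE)$ stays Hodge. By the semiregularity theorem (\cite{BF}, and \cite{Pr} for twisted complexes), smoothness follows if the semiregularity map is injective on $\Ext^2(FE,FE)$.

Its composite with $HH^2(X_0)\to\Ext^2(FE,FE)$ is the action of $HH^2(X_0)$ on the Mukai vector of $FE$. If this had rank $\leq1$, then $FE$ would be atomic \cite{Be}. This means that its Mukai vector is a multiple of the harmonic part of a square $\tilde w^2$, with $\tilde w$ in the extended Mukai lattice. The Euler form of such a vector is a positive multiple of $q(\tilde w)^2$, as one sees on $\cO_{X_0}$. But $\chi(FE,FE)=-2w^2<0$.
\end{proof}

The Mukai form on these moduli spaces is the component of $\ch_2$ of the universal complex along $H^{0,2}(X_t)$. A smooth projective moduli space $M(w)$ on $S$, with $w\in N$, thus deforms to a manifold of $K3^{[m]}$ type parametrizing complexes on $X$. We still denote it by $M(w)$. We put
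$$\xi=-\ch_2:M(w)\longrightarrow\CH^2(X).$$
This map is additive in triangles and invariant under duality. The cohomology class of $\xi$ identifies the primitive $H^2$ of $M(w)$ with that of $X$, both being $N^\perp$. So $M(w)$ is generic and Corollary \ref{cancel} applies to it.

\begin{lemm}\label{hall} Let $E_1\to E_2\to E_3$ be a triangle on $S$, with $E_i\in M(w_i)$ as above. Assume that $\Ext^i(E_3,E_1)=0$ for $i\neq1,2$, and that $E_2$ determines the class in $\PP\Ext^1(E_3,E_1)$. Then $\xi(y_2)\equiv\xi(y_1)+\xi(y_3)$ has a link in $\prod M(w_i)$ for very general $t$.
\end{lemm}
\begin{proof} Put $2n_i=w_i^2+2$. By (F1), the relative $R\Hom$ is locally a complex $V^1\to V^2\to\cdots$ with ${\rm rk}\,V^1-{\rm rk}\,V^2=(w_1,w_3)$. So the space of extensions up to scalars has dimension at least
$$2n_1+2n_3+(w_1,w_3)-1+\dim\Delta=n_1+n_2+n_3+1.$$
Its map to the relative triple product is finite at the given point. The image of the central fiber is isotropic, so it has dimension $\leq\sum n_i$. Hence the germ dominates $\Delta$, and its fibers are links.
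\end{proof}

Let $\cK$ be the universal complex on $M(v)\times X$, normalized by $c_1(\cK)=0$. At $t=0$ it is a rank $2$ bundle off the diagonal. Near the diagonal it is a free complex of ranks $1,4,1$, each differential of which is a system of equations of the diagonal. This structure persists and identifies $M(v)$ with $X$. Put $\kappa=c_2(\cK)$, so that $\xi=\kappa$ on $M(v)$. The component of $\kappa$ in $H^2\otimes H^2$ is $\pm q^{-1}$.

Fix an irreducible uniruled divisor $D\subset X$ \cite{CMP}, and a resolution $\widetilde D$ ruled over a smooth surface $B$. Let $V\subset\CH_0(X)$ be the group of degree $0$ cycles supported on $D$. We will use the following observation.

\medskip
$(*)$ {\it If $y\in\CH^2(X)$ is a difference of two members of a family parametrized by a hyper-K\"ahler manifold, then $y_{|\widetilde D}$ is pulled back from $B$.}

\medskip
Indeed, on a blow-up of $B\times\PP^1$, the other summands of $\CH^2$ are Picard groups or discrete, and the parameter space has no nonconstant map to a Picard variety.

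\begin{prop}\label{quad} Let $\mathbf{k}$ be the multiple of the correspondence $z\mapsto h^2\kappa(z)$ which acts as $1$ on $H^{4,2}(X)$. Then $(\mathbf{k}-1)(\mathbf{k}+11)=0$ on $V$. In particular, $\kappa$ is injective on $V$.
\end{prop}
\begin{proof} The local structure of $\cK$ gives $c_3(\cK)=0$ and $c_4(\cK)=\Delta_X$ in the Chow ring (\cite{Ma2}, \cite{MZ}). Hence $\ch_4(\cK)_*=(\tau-1)/6$, where $\tau=(\kappa^2/2)_*$.

At $t=0$, (F1) gives $\cK\circ\cK\cong\cK[1]\oplus\cK[-1]$, and shows that $\Ext^*(\cK,\cK)$ is concentrated in even degrees. So this object is rigid and the isomorphism holds on $X$, as in \cite{MM}. On homologically trivial $1$-cycles, $\kappa_*$ vanishes since $\Pic^0(X)=0$. Grothendieck-Riemann-Roch therefore gives $\ch_4(\cK)_*^2=-2\,\ch_4(\cK)_*$ on them, that is,
$$(\tau-1)(\tau+11)=0.$$

Let $R$ be a general fiber of $\widetilde D\to B$ and $x\in R$. On $\PP^1\times X$ we have $\kappa=1\times\kappa(x)+pt\times ah$, with $a=\pm(h\cdot R)/q(h)$. Hence $\tau[R]=ah\cdot\kappa(x)$. Let $\mathcal{R}$ be the span of the differences of such fibers. By $(*)$, and since $D$ is proportional to $h$, the operator $\tau$ preserves $\mathcal{R}$. The surjection $h:\mathcal{R}\to V$ carries $\tau$ to $\pm h^2\kappa/q(h)$, which is $\mathbf{k}$ by the Fujiki relation.
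\end{proof}

\begin{rema}\label{level}{\rm The image of $\widetilde D\times_B\widetilde D$ is a link for $[x]\equiv[y]$. By Corollary \ref{cancel}, we can therefore require all the coordinates in $X$ of a link to lie in $D$. Proposition \ref{quad} then turns a link for $\sum a_i\kappa(x_i)\equiv0$ into a link for $\sum a_i[x_i]\equiv0$. The latter statement no longer refers to the central fiber.}
\end{rema}

\section{Division by $2$ and by $3$\label{sec3}}

\begin{prop}\label{div} On every generic polarized fourfold of $K3^{[2]}$ type, the relations
$$2[x]\equiv[y_1]+[y_2],\qquad 3[x]\equiv[y_1]+[y_2]+[y_3]$$
have links.
\end{prop}

\subsection{The central fiber}

Fix the lattice $N\ni v,h$ of the given type. Choose a primitive isotropic $f_0\in v^\perp$ with $(h,f_0)=ad$ and $a\gg0$. Then $ah=f_0+kf_1$, with $f_1$ primitive isotropic and $k\geq1$. Take a very general period orthogonal to $v,h,f_0$.

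As in Step 1 above, there are no walls for $v,2v,3v$. By \cite{BM}, $f_i$ is the class of a point on a twisted double plane $(S_i,\alpha_i)$. On each of them, $M=M(3v)$ is a moduli space of semistable one-dimensional sheaves, with support map $\pi_i:M\to|3H_i|=\PP^{10}$.

It is also the moduli space for a stability condition whose central charge lies in $N\otimes\CC$. As $a\gg0$, every class of square $\geq-2$ whose central charge is bounded by a given constant lies in $N$. All this persists under small deformations preserving $v,h,f_0$. The points where $\alpha_0$ is trivial are dense among these, and we choose one. We are then in case (B), with $S=S_0$.

Let $C\in|H_0|$ be smooth. The moduli space $U_C$ of semistable rank $3$ bundles on $C$, of the appropriate degree, is a Lagrangian subvariety of $M$. The involution $\DD$ preserves the fibers $SU_C(3)$ of the determinant map. On each it is the covering involution of the theta map $SU_C(3)\to|3\Theta|=\PP^8$, which is a double cover \cite{Or}. Hence $P=U_C/\DD$ is a $\PP^8$-bundle over an abelian surface. The essential point is that $P$ is {\it smooth}.

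Let $L\in X_0$ be a line bundle on $C$, and $p=[L^{\oplus3}]$. Let $Z\to\Delta$ be the Kuranishi space of $F(L)^{\oplus3}$. The group $G={\rm PGL}_3\rtimes\langle\DD\rangle$ acts on $Z$ and on $R=\Ext^1_C(L,L)\otimes\mathfrak{gl}_3$, where $\DD$ acts by transposition. Let $\mu$ be the moment map of $T^*R$.

\begin{lemm}\label{local} There is a $G$-isomorphism of germs $Z\cong\mu^{-1}(0)\times\Delta$ under which the bundles on $C$ form the zero section $R\times0$.
\end{lemm}
\begin{proof} By (F1), $Z_0$ is the Kuranishi space of $L^{\oplus3}$, which is isomorphic to its tangent cone $\mu^{-1}(0)$ by \cite{BZ}. Averaging the Euler field and linearizing it makes this isomorphism $G$-equivariant. The bundles on $C$ form the graph of an equivariant map $R\to R^*$ on which $\mu$ vanishes. Since $\mu$ is linear on the fibers of $T^*R$, a shear moves this graph to the zero section.

The cone $\mu^{-1}(0)$ is a normal complete intersection whose nonstable points have codimension $3$. Its quotient by ${\rm PGL}_3$ is factorial and Cohen-Macaulay, with singular locus of codimension $6$ (see \cite{KLS}). By Proposition \ref{smooth}, $Z$ is smooth over $\Delta$ at the stable points of $Z_0$. As $Z_0$ is reduced, $Z$ is flat over $\Delta$.

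We now argue as in \cite{Na}. Let $M^\circ$ be the smooth locus of a small conical neighborhood of $p$ in $M$. Then $H^1(\cO_{M^\circ})=H^2(\cO_{M^\circ})=0$ by depth, and $\Pic\,M^\circ=0$. Hence $H^2(M^\circ,\CC)=0$ and $\mathbb{H}^2(M^\circ,\Omega^{\geq1})=0$. The last group governs the deformations of $M^\circ$ as a symplectic manifold. So $Z/\!/{\rm PGL}_3$ is formally trivial over $\Delta$, and $\partial/\partial t$ lifts to a vector field on it.

This field lifts to the stable locus $Z^s$, since $H^1(Z^s,\cO)\otimes\mathfrak{sl}_3=0$ by depth. It extends to $Z$ by normality. Average it under $G$ and integrate.
\end{proof}

Let $\varpi:R\to R/\!/G=P$ be the local quotient map. The map $(r,\omega)\mapsto(r,d\varpi_r^*\omega)$ descends to a map
$$c:T^*P\longrightarrow\mu^{-1}(0)/\!/G=M/\DD$$
near $p$. It is the inclusion on the zero section, and a local isomorphism over the stable points not fixed by $\DD$. It respects the standard symplectic forms. Two volume forms on $M/\DD$ differ by a unit, so the Mukai form also pulls back to a symplectic form.

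Let $\nu=(\nu_1,\ldots,\nu_l)$ be a partition of $3$. If $r$ corresponds to $\bigoplus L_i^{\oplus\nu_i}$, then $(r,d\varpi_r^*\omega)$ is fixed by $\prod{\rm GL}_{\nu_i}$. By Lemma \ref{local}, for every $t$,
\begin{equation}\label{strata}
c(r,\omega)\ \mbox{ represents }\ \textstyle\bigoplus\cK_{x_i}^{\oplus\nu_i}\ \mbox{ for some } x_i\in X_t.
\end{equation}

\subsection{Lines in $\PP^8$}

\begin{lemm}\label{line} We can choose $p$ and a line $\lambda\subset\PP^8$ through $p$ with the following properties. All points of $\lambda\setminus p$ are stable. At some point not fixed by $\DD$, a local lift of $\lambda$ is transverse to the divisor swept out by the rulings of $\pi_1$.
\end{lemm}
\begin{proof} The strictly semistable locus has dimension $5$ in $\PP^8$, so a general line through $p$ has the first property.

The map $\pi_1:U_C\to\PP^{10}$ is finite and surjective, and the nodal discriminant in $|3H_1|$ has degree $78$. Suppose that all components of its pull-back which meet a general $SU_C(3)$ are nonreduced. As $78/2>11$, the ramification formula makes $K_{U_C}$ positive on a general complete intersection curve of $SU_C(3)$. This is absurd, since $SU_C(3)$ is Fano.

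So there is a reduced component. It is not fixed pointwise by $\DD$: otherwise $\DD$ would act trivially on $\PP^{10}$, and being symplectic, it would be the identity at a fixed point where $\pi_1$ is smooth. This component cuts out a hypersurface in $\PP^8$. The points $L^{\oplus3}$ span $\PP^8$, since the Heisenberg representation is irreducible. So one of them is not a vertex of the hypersurface, and a general line through it will do.
\end{proof}

\begin{proof}[Proof of Proposition \ref{div}]
At its stable fixed points on $U_C$, the involution $\DD$ is a reflection of $U_C$, so $M/\DD$ has transversal $A_1$ singularities there. Define a smooth symplectic family $\mathcal{W}\to\Delta$ along $\lambda$ as follows. Away from $p$, take the relative moduli space of simple complexes, divide by duality, and blow up the $A_1$ locus. Near $p$, glue in $T^*P\times\Delta$ by means of $c$.

The manifold $P$ lifts to a smooth Lagrangian of $W_0$ along $\lambda$. Therefore
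$$0\to\cO(1)^7\oplus\cO^2\to N_\lambda\to\cO(-2)\oplus\cO(-1)^7\oplus\cO^2\to0.$$
Attach to $\lambda$ a chain of $k$ rulings of $\pi_1$, using Lemma \ref{line}. The double cover of $\lambda$ has degree $2$ on the theta bundle, so its class is twice that of a ruling of $\pi_0$. The class of the tree is thus proportional to $f_0+kf_1=ah$. The Mukai form is a K\"unneth component of $\ch_2$, so its period on the tree is a multiple of $q(h,\sigma_{X_t})=0$. By Lemma \ref{ran}, the deformations of the tree with two marked points $p_1,p_2$ have dimension $\geq21$. We start from $p_1=p$ and a general $p_2\in\lambda$, which lifts to a stable bundle $E\in M$.

Fix a partition $\nu$ of length $l$. Require the projection of $p_1\in T^*P$ to be $\bigoplus L_i^{\oplus\nu_i}$, with the $L_i$ near $L$. This adds $2l$ parameters and $10$ equations, so the resulting germ has dimension $\geq2l+11$. By (\ref{strata}) it maps to the relative product $X^l\times M$. The points $p_1,p_2$ are joined by rational curves and $\xi$ is invariant under duality, so along the germ
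\begin{equation}\label{rel3}
\textstyle\sum\nu_i\kappa(x_i)=\xi(p_2).
\end{equation}

This map is finite at the base point. Indeed, by Lemma \ref{tail} we may ignore the tails. A section of $N_\lambda$ vanishing at $p_2$ lies in $\cO(1)^7$, so it is tangent to $P$. If $p_1$ stays in the cotangent fiber over $p$, the section also vanishes at $p$, hence is zero. As in Lemma \ref{hall}, isotropy now shows that (\ref{rel3}) holds on a germ of dimension $2l+10$ in each nearby fiber.

It remains to replace the singular factor $M$ by smooth ones. Let $(v,u)$ be a basis of $N$, fixed before $a$, with $(u,v)>3$ and $u$ of smaller phase than $v$. For $Q\in M(u)$, every nonsplit extension $Q\to Q'\to E$ is stable. Indeed, its stable factors have classes in $N$, in the cone spanned by $u$ and $v$. So all but one of them have the phase of $E$, and a stable subobject of that phase would split the extension.

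In the same way, the cone of a nonzero map $Q\to E$ is stable. If such a map existed for all $Q$, we would get a rational map $M(u)\dashrightarrow M(3v-u)$ preserving the symplectic forms up to sign. The target has smaller dimension, so this is impossible. Hence $\Hom(Q,E)=0$ for general $Q$.

For such $Q$, the complex $R\Hom(E,Q)$ is concentrated in degree one, and the pair $(Q,Q')$ determines $E$ and the extension. The projective bundle of extensions over (\ref{rel3}) is then a link for
$$\textstyle\sum\nu_i\kappa(x_i)\equiv\xi(Q')-\xi(Q)$$
in $X^l\times M(u)\times M(u+3v)$. Compare $\nu=(3)$ and $\nu=(2,1)$ with $\nu=(1,1,1)$, and apply Corollary \ref{cancel} and Remark \ref{level}.
\end{proof}

\section{The case of $S^{[2]}$: self-dual bundles\label{sec4}}

We now work in case (A), with $\Pic\,S=\mathbb{Z}H$ and $H^2=2g-2$. Let $2\delta$ be the class of the exceptional divisor. We take $N=\langle v,(0,H,-m)\rangle$ in the following three situations.
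$$\begin{array}{c|c|c|c|c}
m&g&h&d&\mbox{divisibility}\\ \hline
2&2s+1,\ s\geq1&H-\delta&2s-1&1\\
4&2s+1,\ s\geq3&H-2\delta&2s-4&1\\
3&\mbox{even},\ \geq6&2H-3\delta&4g-13&2
\end{array}$$
In each of them $h$ is ample, by the description of the nef cone in \cite[\S13]{BM}.

\subsection{A second fourfold and triality}

Let $g=2s+1$, and let $S'=M(2,H,s)$, with $\Pic\,S'=\mathbb{Z}H'$. By Mukai \cite{Mu}, $S'$ is a $K3$ surface parametrizing slope stable bundles $U_{p'}$. The (twisted) universal bundle $U$ induces an isometry $H^2(S,\QQ)\cong H^2(S',\QQ)$. It sends $H$ to $2H'$ if $s$ is even, and to $H'$ if $s$ is odd. In the latter case, $U$ also exhibits $S$ as $M(2,H',s)$.

Let $Y,Y'$ be the blow-ups of $S^2,S'^2$ along the diagonals. On $S\times Y'$, consider $U_{p'_1}\otimes U_{p'_2}(-H)$. The antisymmetric part of its direct image is a family $G$ of bundles of class $4v$, parametrized by $X_0'=S'^{[2]}$. At a reduced point, $G$ is the tensor product, and $H^*(S,G)=0$. At a nonreduced point, it is the extension of $\cO$ by ${\rm End}_0U_{p'}$ given by the tangent vector.

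These bundles are simple and pairwise nonisomorphic, and $\cU=F(G)$ is a vector bundle of rank $8$ on $X_0\times X_0'$. The modification along the exceptional divisor of $Y'$ is by ${\rm End}_0U_{p'}$, which has $\chi=-2$. So $R^2\Gamma(S,G)$ is generically a line bundle on the reduced exceptional divisor of $X'_0$, and $\det R\Gamma(S,G)=2\delta'$.

\begin{lemm}\label{trial} The bundle $\cU$ is orthogonal, up to a twist. If $s$ is odd and $\cU'$ is obtained by exchanging $S$ and $S'$, then $\mathfrak{so}(\cU)\cong\mathfrak{so}(\cU')$ as bundles of Lie algebras.
\end{lemm}
\begin{proof} It suffices to work in codimension one on $Y\times Y'$, equivariantly for the two involutions. Let $z,z'$ be anti-invariant equations of the exceptional divisors, and let $U_{ij}$ be the fiber of $U$ at $(p_i,p_j')$. Off these divisors, $\cU$ is
$$A=(U_{11}\otimes U_{12})\oplus(U_{21}\otimes U_{22}).$$
We equip $A$ with the difference of the two determinant forms.

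Along $z=0$, the fiber of $\cU$ at $Z\in S^{[2]}$ is $H^0(G\otimes\omega_Z)$. So $\cU$ is obtained from $A$ by allowing a simple pole in the antidiagonal. Up to a scalar it is $z^{-\omega}A$, where $\omega$ acts by $\frac12$ on the antidiagonal and by $-\frac12$ on the diagonal.

Along $z'=0$, we have $G=\bigwedge^2\oplus z'\Sym^2$, and $\cU$ is the kernel of $G_{p_1}\oplus G_{p_2}\to R^2\Gamma(S,G)=\cO/z'^2$. This map adds the two $\bigwedge^2$ components. Up to a scalar $\cU$ is $z'^{-\omega'}A$, where $\omega'$ acts by $1$ and $-1$ on the antidiagonal and diagonal of $\bigwedge^2\oplus\bigwedge^2$, and by $0$ on $\Sym^2\oplus\Sym^2$.

Both $\omega$ and $\omega'$ lie in $\mathfrak{so}(A)$, which proves the first assertion. Note that ${\rm tr}(\omega\omega')>0$ on $z=z'=0$.

For $\cU'$, the bundle $A$ is replaced by $A'=(U_{11}\otimes U_{21})\oplus(U_{12}\otimes U_{22})$. By triality,
$$\mathfrak{so}(A)=\textstyle\bigoplus\mathfrak{sl}(U_{ij})\oplus\bigotimes U_{ij}=\mathfrak{so}(A').$$
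This identification is unique up to the automorphism $\epsilon$ acting by $-1$ on the last summand. It exists globally, since $Y\times Y'$ is simply connected.

Each of the two involutions has two lifts extending its action on $\bigoplus\mathfrak{sl}(U_{ij})$, and they differ by $\epsilon$. Over the fixed divisor, their fixed subalgebras have dimensions $16$ and $12$. Both $\cU$ and $\cU'$ induce the first lift, with fixed algebra $\mathfrak{gl}_4=\mathfrak{so}_6\oplus\mathfrak{so}_2$. Its center contains exactly two elements with adjoint eigenvalues $0,\pm1$, namely $\pm\omega$, respectively $\pm\omega'$. The automorphism $\epsilon$ changes both signs. We may therefore assume that the two modifications agree along $z=0$. They then agree along $z'=0$, since the Killing product of $\omega$ and $\omega'$ is positive for both.
\end{proof}

At a reduced point of $X'_0$, the self-dual deformations of $G$ have tangent space $H^1(\bigwedge^2G)$, of dimension $4$. So $X_0'$ is a component of the fixed locus of duality. By Proposition \ref{smooth}, it deforms to a fourfold $X'$ parametrizing orthogonal bundles on $X$. Let $\eta\in\CH^2(X'\times X)$ be $-\ch_2$ of the deformed $\cU$, normalized by $c_1=0$.

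The component of $\eta$ in $H^2\otimes H^2$ is twice an isometry, which is Mukai's isometry on $H^2(S)$ and sends $\delta$ to $\delta'$. This follows from $c_2(G)\equiv2c_2(U_{p_1'})+2c_2(U_{p_2'})$ and $\det R\Gamma(S,G)=2\delta'$. Hence $X'$ is generic, with the following polarization:
\begin{equation}\label{types}
\begin{array}{ll}
s\mbox{ odd}:&H'-\frac m2\delta',\ \mbox{of the same type as } h;\\[2pt]
s\mbox{ even},\ m=2:&2H'-\delta',\ \mbox{of degree } 2d\mbox{ and divisibility }2;\\[2pt]
s\mbox{ even},\ m=4:&H'-\delta',\ \mbox{of degree } 2d/4\mbox{ and divisibility }1.
\end{array}
\end{equation}

\begin{rema}\label{sym}{\rm Let $s$ be odd. By Lemma \ref{trial}, $\PP(\cU')$ is associated with $\mathfrak{so}(\cU)$, so it deforms with $\cU$ and has the same normalized $\ch_2$. Hence our construction, applied to $X'$, gives back $X$ with the {\it transposed} cycle ${}^t\eta$.}
\end{rema}

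\subsection{Lagrangian quotients}

Let $M_r$ be the moduli space with Mukai vector $(r,H,-m-r)\in N$. For $r\geq0$ it consists of stable sheaves. For $r<0$ it consists of the complexes $E^\vee[1]$, with $E$ stable of class $(-r,H,m+r)$. Put $M_*=M_1$ if $m=2$, and $M_*=M_0$ if $m=3,4$.

\begin{prop}\label{bn} For $m=3$, the relation $\xi(Q)\equiv0$ has a link in $M_*$. For $m=2,4$, the relation $\eta(z)\equiv2\xi(Q)$ has a link in $X'\times M_*$.
\end{prop}
\begin{proof} A very general $C\in|H|$ has simple Jacobian and is Brill-Noether-Petri general \cite{La}. Each pencil $A$ of minimal degree on $C$ satisfies $h^0(K_C-2A)=0$, and gives a stable bundle
$$0\to\cO^2\to U\to K_C-A\to0.$$
For even $g$, the bundle $U$ is rigid. For odd $g$, the pencils form a curve and $U\in S'$. It varies with $A$, since the determinant map ${\rm Gr}(2,H^0(U))\to|H|$ is finite.

We define an exact sequence $0\to K\to G\to Q\to0$, with $Q\in M_*$, as follows.
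\begin{itemize}
\item For $m=3$, take $G=\Sym^2U(-H)$ and $Q=K_C-2A$.
\item For $m=4$, take $G=U_1\otimes U_2(-H)$ and $Q=K_C-A_1-A_2$, for two distinct nearby pencils.
\item For $m=2$, take $G=U_1\otimes U_2(-H)$ and $Q=I_Z(H)$. Here $Z=Z_1\sqcup Z_2$, and $Z_i$ is the zero locus of a general section of a general $U_i\in S'$.
\end{itemize}
In all cases $H^*(G)=0$. For $m=3$, the bundle $G$ is an isolated self-dual point, as $H^1(\bigwedge^2G)=H^1(G)=0$.

We have $h^0(Q)=0$, and hence $h^1(Q)=m$. For $m=3,4$ this follows from the Petri condition and semicontinuity. For $m=2$, start with $Z_i\in|A_i|$. By the case $m=4$, the only member of $|H|$ through $Z$ is then $C$. Nearby triples $(C,Z_1,Z_2)$ depend on $g+4=2s+5$ parameters, and pairs $(Z_1,Z_2)$ depend on $2s+6$. So a general pair lies on no member of $|H|$.

Next, there is a triangle $K\to\cO^m\to Q^\vee[1]$. For $m=4$, let $x$ be a local equation of $C$, and write $U_1=\langle a_1,a_2/x\rangle$ and $U_2=\langle b_1,b_2/x\rangle$. Then
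$$G=\langle xa_1b_1,\,a_1b_2,\,a_2b_1,\,a_2b_2/x\rangle,\qquad K=\langle xa_1b_1,\,a_1b_2,\,a_2b_1,\,a_2b_2\rangle\subset\cO^4,$$
and $\cO^4/K=A_1+A_2=Q^\vee[1]$. The case $m=3$ is the symmetric part of this computation. For $m=2$, the map is $K\to K/\cO(-H)=I_{Z_1}\oplus I_{Z_2}\subset\cO^2$. As $H^0(K)=0$, the map $\cO^m\to Q^\vee[1]$ is the evaluation map. Thus $K=\DD Q$.

In each case, the quadratic form of $G$ restricts on $K$ to the pull-back of a constant form $b$ on $\cO^m$. Hence the map $G=G^\vee\to K^\vee/\cO^m=\DD K$ has kernel $K$. So our sequence is isomorphic to its transform by $\DD$. Its class $e$ is therefore an eigenvector of the transposition on
$$R\Hom(Q,\DD Q)={\rm Cone}\big(R\Gamma(Q^\vee)^{\otimes2}\to R\Gamma(Q^\vee\otimes Q^\vee)\big).$$
The image of $e$ in $\CC^m\otimes\CC^m$ is the symmetric tensor $b^{-1}$.

Put $\mathcal{A}=\mathcal{E}xt^1(Q,\cO)$, a line bundle on $C$ or on $Z$. We have $R\Gamma(Q^\vee)=\CC^m[-1]$ and $\bigwedge^2Q^\vee=\mathcal{A}^{2}[-2]$. So the eigencomplex containing $e$ is
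$$\Sym^2\CC^m\longrightarrow H^0(\mathcal{A}^2),$$
in degrees $1$ and $2$. Its kernel consists of the quadrics containing the image of $C$ or $Z$ in $\PP^{m-1}$. This image is a pair of points, a conic, or a space curve, and it lies on a single quadric. In the last case, a second quadric would make it rational or elliptic, which the generality of $C$ excludes. So the cokernel has dimension $2s+2$, $g$, $g-2$ for $m=2,3,4$ respectively.

By (F1), the same eigencomplex computes the corresponding part of $\Ext^i(FQ,(FQ)^\vee)$ for $i=1,2$. (The two transpositions agree up to sign, because $\DD$ has simple Fourier-Mukai kernel.) Hence the locus in the relative $M_*$ where $e$ persists is defined by that number of equations. Writing $\dim M_*=2n$, it has dimension $\geq n+1$ for $m=3$, and $\geq n+3$ for $m=2,4$.

Along this locus, the middle term is a self-dual deformation of $FG$. So it is the isolated one for $m=3$, and a point of $X'$ otherwise, and its class $\xi$ is $2\xi(Q)$. We conclude by isotropy of the central fiber, as in Lemma \ref{hall}.
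\end{proof}

\begin{lemm}\label{down} The relation $\xi(Q_1)+\xi(Q_2)\equiv\sum_{i=1}^k\kappa(x_i)$ has a link in $M_*^2\times X^k$, where $k=3$ for $m=3$ and $k=4$ otherwise.
\end{lemm}
\begin{proof} There are triangles $I_Z\to E_{r+1}\to E_r$, with $Z\in S^{[2]}$ reduced and $E_r\in M_r$, as follows. Below, $C\in|H|$ is smooth, and $Z'$ is reduced, disjoint from $Z$, and of the length prescribed by the Mukai vectors.
\begin{itemize}
\item For $r=0$, take $I_Z\to I_{Z\cup Z'}(H)\to\cO_C(H-Z')$, with $Z'\subset C$ and $Z\cap C=\emptyset$.
\item For $r=-1$, take $I_Z\to\cO_C(Z'-Z)\to I_{Z'}(H)^\vee[1]$, with $Z,Z'\subset C$.
\item For $r=-2$ and $m=3,4$, take $I_Z\to I_{Z'}(H)^\vee[1]\to E^\vee[1]$. Here $E$ is the Lazarsfeld-Mukai bundle of a complete base point free pencil of degree $g-m+3$, and $Z\cup Z'$ is a member of the pencil.
\end{itemize}
In each case $\Ext^i(E_r,I_Z)=0$ for $i\neq1,2$, and the middle term determines the extension. For $r=0$ this is because $\Hom(E_1,E_0)=\CC$. For $r=-1$ the extension class is the equation of $C$. For $r=-2$ it is a section of $E$, which is determined by its zero locus because $E$ is simple and $H^1(E)=0$. Lemma \ref{hall} gives links for $\xi(E_{r+1})\equiv\xi(E_r)+\kappa(x)$.

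Let $r,r'<0$ with $r+r'=-m$. By Brill-Noether duality \cite{Ma1}, for general $E$ of class $(-r,H,-r')$, the cone of $H^0(E)\otimes\cO\to E$ lies in $M_{r'}$. Thus $\DD[1]$ identifies germs of $M_r$ and $M_{r'}$. Its graph deforms to a link for $\xi(E_r)+\xi(E_{r'})\equiv0$. Use $(r,r')=(-1,-1),(-1,-2),(-2,-2)$ for $m=2,3,4$, and cancel.
\end{proof}

Combining Proposition \ref{bn}, Lemma \ref{down}, Remark \ref{level}, and the first relation of Proposition \ref{div} for both $X$ and $X'$, we get the following.

\begin{coro}\label{rels} For $m=3$, the relation $[x_1]+[x_2]+[x_3]\equiv0$ has a link. For $m=2,4$, the relation $\eta(z)\equiv4\kappa(x)$ has a link contained in $D'\times D$, where $D'\subset X'$ and $D\subset X$ are irreducible uniruled divisors.
\end{coro}

\section{Proof of the main theorem\label{sec5}}

\begin{prop}\label{four} Let $m=2$ or $4$, and let $s$ be odd. Then either $X$ contains a constant cycle surface, or the relation $[y]\equiv4[x]$ has a link.
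\end{prop}
\begin{proof} By Corollary \ref{rels} and Remark \ref{sym}, there are links $\Gamma_1,\Gamma_2\subset D'\times D$ for
$$\eta(z)\equiv4\kappa(x)\ \mbox{ in }\CH^2(X),\qquad{}^t\eta(y)\equiv4\kappa'(z)\ \mbox{ in }\CH^2(X').$$
We shall convert the second relation into one in $\CH^2(X)$.

The two projections of a Lagrangian in $X'\times X$ have the same dimension. If this dimension is $2$ for one of the $\Gamma_i$, then $\Gamma_i$ is a product. Proposition \ref{quad} then gives a constant cycle surface in $X$ or in its conjugate $X'$. Otherwise, each $\Gamma_i$ gives a surface $\Sigma_i$, generically finite over the bases $B'$ and $B$ of $D'$ and $D$. Choose rational sections of the two rulings and resolve, so that $\Sigma_i$ maps to $X'$ and to $X$.

On $\Sigma_1\times X$, the cycles $\eta$ and $4\kappa$ differ by a sum of external products. This follows from the Bloch-Srinivas argument and $\Pic^0(X)=0$. Compose each of them with its transpose. By $(*)$, the resulting multiplications by the images of $\Sigma_1$ may be replaced by positive multiples of $h'^2$ and $h^2$. We obtain, for some $c\neq0$,
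\begin{equation}\label{square}
\eta\circ h'^2\circ{}^t\eta=c\;\kappa\circ h^2\circ\kappa\quad\mbox{on }\CH_0(X)_{\rm hom}.
\end{equation}
The surface $\Sigma_2$ gives the symmetric identity on $X'$.

Let $\mathbf{e}$ and $\mathbf{e}'$ be multiples of $h^2\circ\eta$ and $h'^2\circ{}^t\eta$ whose composites act as $1$ on $H^{4,2}$. By Mumford's theorem, the two identities give
$$\mathbf{e}\mathbf{e}'=\mathbf{k}^2,\qquad\mathbf{e}'\mathbf{e}=\mathbf{k}'^2.$$
Choose a polynomial $f$ with $f(1)=1$ and $f(121)=-1/11$. By Proposition \ref{quad}, $\mathbf{k}f(\mathbf{k}^2)=1$ on $V$, and similarly on $V'$.

Let $(\zeta,\upsilon)\in V'\times V$ be the difference of two points of $\Gamma_2$. Then $\mathbf{k}'\zeta=c_1\mathbf{e}'\upsilon$ for a constant $c_1$, so
$$\zeta=c_1f(\mathbf{e}'\mathbf{e})\mathbf{e}'\upsilon=c_1\mathbf{e}'f(\mathbf{k}^2)\upsilon.$$
By (\ref{square}), it follows that
$$\eta(\zeta)=c_2\,\kappa\big(\mathbf{k}f(\mathbf{k}^2)\upsilon\big)=c_2\,\kappa(\upsilon).$$
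To find $c_2$, look at $2$-forms. As $\eta$ is twice an isometry, the relation defining $\Gamma_2$ reads $2\sigma_X=4\sigma_{X'}$, and the new one reads $2\sigma_{X'}=c_2\sigma_X$. Thus $c_2=1$.

So $\Gamma_2$ is a link for $\eta(z)\equiv\kappa(y)$. Cancelling $\eta$ against $\Gamma_1$ and applying Remark \ref{level} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] The hypothesis says that $-d$ is not a square in $\QQ_2$. So we may assume that $h$ is primitive and that $X$ is generic. By Proposition \ref{div} and Corollary \ref{cancel}, a link for
\begin{equation}\label{three}
[y_1]+[y_2]+[y_3]\equiv0
\end{equation}
gives a link for $3[x]\equiv0$. This is a constant cycle surface, even integrally by Roitman's theorem.

\medskip
{\it Divisibility $2$.} Here $d\equiv3$ mod $8$. For $d=3$, the fourfold is a Fano variety of lines, treated in \cite{Vo}. For $d\geq11$, write $d=4g-13$ with $g\geq6$ even. Corollary \ref{rels} gives (\ref{three}).

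\medskip
{\it Divisibility $1$ and $d\equiv1,2$ mod $4$.} These are the cases $m=2,4$ with $s$ odd. By Proposition \ref{four}, we may assume that $[y]\equiv4[x]$ has a link. By Proposition \ref{div}, so has $4[x]\equiv[y_1]+\cdots+[y_4]$. Cancelling $4[x]$, and then $[y]$ against $[y_4]$, gives (\ref{three}).

\medskip
{\it Divisibility $1$ and $d\equiv3,0$ mod $4$.} These are the cases $m=2,4$ with $s$ even. By (\ref{types}), $X'$ either has divisibility $2$ and the same $d$, or has $d/4$ in place of $d$. By the first case, or by induction on $d$, it contains a constant cycle surface. This surface is a link for $\eta(z)\equiv0$. By Corollary \ref{rels} we get a link for $\kappa(x)\equiv0$, and by Remark \ref{level} one for $[x]\equiv0$.

\medskip
Thus $\dim S_2X\geq2$, and $\dim S_1X\geq3$ by \cite{CMP}. The opposite inequalities are in \cite[Theorem 1.3]{Vo}.
\end{proof}

\begin{rema}\label{last}{\rm A nondegenerate quadratic form of rank $\geq2$ over $\QQ_2$ represents more than one square class. By weak approximation, if $X$ is projective of Picard number $\geq2$, it has an ample class $h$ such that $-q(h)/2$ is not a square in $\QQ_2$. So Theorem \ref{main} applies to $X$.

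For the remaining degrees $d=4^a(8b+7)$, the last step of the proof still reduces Conjecture \ref{conj} to the case of divisibility $2$ and $d\equiv7$ mod $8$. There it is equivalent, for generic $X$, to the existence of a link for (\ref{three}). We have not been able to construct one.}
\end{rema}

\end{document}
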